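# The classical field limit of the Bose gas in a harmonic trap and in infinite volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions two and three, nonlinear Gibbs measures have been derived from the quantum Bose gas when the one-body Hamiltonian $h$ satisfies $\operatorname{tr}h^{-2}<\infty$. This condition excludes the harmonic trap and the infinite gas. We remove it. For every trap $|x|^\theta$ with $\theta>0$, at any coupling strength and any renormalized chemical potential, all reduced density matrices converge to the correlation functions of the renormalized Hartree Gibbs measure. For the homogeneous gas at sufficiently negative chemical potential, the thermodynamic and classical field limits exist and commute.

## 1. Introduction

### 1.1 The model

Let $d\in\{2,3\}$ and $\langle x\rangle=1+|x|$. Fix $\alpha>0$ and $C_0\ge1$. We make two assumptions.

**(U)** The external potential $U\ge0$ is continuous and $1+U(x+y)\le C_0(1+U(x))\langle y\rangle^\alpha$. We call $U$ a *trap* if also $\int e^{-tU}<\infty$ for all $t>0$. A trap necessarily tends to infinity.

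**(W)** The interaction $w$ is real, continuous and positive definite, $\bar w:=\int w>0$, and
$$\sum_{z\in\mathbb Z^d}\langle z\rangle^\alpha J(z)<\infty,\qquad J(z):=\sup_{x\in z+[-1,1]^d}|w(x)|.$$

For $\nu\in(0,1]$ let $G_\nu$ be the kernel of $\nu(e^{\nu(1-\Delta)}-1)^{-1}$ on $\mathbb R^d$. The constant $\varrho_\nu=G_\nu(x,x)$ diverges like $\log(1/\nu)$ for $d=2$ and like $\nu^{-1/2}$ for $d=3$. For $\mu\in\mathbb R$, consider
$$H_n=\sum_{j=1}^n\big(-\Delta_j+U(x_j)-\mu-\bar w\varrho_\nu\big)+\nu\sum_{j<l}w(x_j-x_l)$$
on the symmetric subspace of $L^2(\mathbb R^{dn})$. Only the chemical potential is renormalized. The rescaled reduced density matrices of the grand canonical state are
$$\gamma^{(k)}_\nu=\frac{\nu^k}{\Xi}\sum_{n\ge k}\frac{n!}{(n-k)!}\operatorname{Tr}_{k+1,\dots,n}e^{-\nu H_n},\qquad \Xi=\sum_{n\ge0}\operatorname{Tr}e^{-\nu H_n}.$$

The problem is to show that, as $\nu\to0$, they converge to the correlation functions
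$$\gamma^{(k)}(\mathbf x,\mathbf x')=\mathbb E_{\mathsf P}\prod_{a=1}^k\phi(x_a)\overline{\phi(x_a')}$$
of the Hartree Gibbs measure $\mathsf P$. Its formal density is
$$\exp\Big(-\int\big(|\nabla\phi|^2+(U-\mu-\infty)|\phi|^2\big)-\frac12\iint|\phi(x)|^2w(x-x')|\phi(x')|^2\Big).\tag{1.1}$$

### 1.2 Previous results

Following work on a modified Gibbs state [5], convergence was proved by Lewin, Nam and Rougerie [13] and by Fröhlich, Knowles, Schlein and Sohinger [6]. Both proofs assume $\operatorname{tr}h^{-2}<\infty$. They cover the torus, and traps $|x|^\theta$ with $\theta>2$ for $d=2$ and $\theta>6$ for $d=3$. The harmonic trap, which is the standard one in experiments, is excluded in both dimensions.

Later work lets the range of $w$ shrink. This has been done on a fixed torus [8, 14, 15] and in two-dimensional traps with $\theta>10$ [4]. In a trap one must also solve a counterterm equation relating $H_n$ to a Wick-ordered Hamiltonian. It is solved in [4, 5] for sufficiently negative chemical potential.

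In infinite volume, the classical field limit is known on the lattice at weak coupling [7]. In the continuum, [9] treats the large-mass limit, which leads to classical particles and needs no Wick ordering.

To my knowledge, the classical field limit for $d=2,3$ was open both for the harmonic trap and for the infinite continuum gas.

### 1.3 New results

Section 2.3 defines measures $\mathsf P_L$, the versions of (1.1) in which the Wick-ordered interaction is cut off at distance $L$. Call $(\mathbf x,\mathbf x')$ *off-diagonal* if $x_a\ne x'_b$ for all $a,b$.

**Theorem 1.** Let $U$ be a trap, let $w$ satisfy (W), and let $\mu\in\mathbb R$.

(a) As $L\to\infty$, the finite-dimensional distributions and the moments of $\mathsf P_L$ converge to those of a probability measure $\mathsf P$ on $\mathcal S'(\mathbb R^d;\mathbb C)$. This measure depends only on $U,w,\mu$, and it is not Gaussian.

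(b) For every $k$, $\gamma_\nu^{(k)}\to\gamma^{(k)}$ as $\nu\to0$, at every off-diagonal point and in operator norm. The convergence also holds in the Schatten class $\mathfrak S^q$ for every $q\in[2,\infty)$ such that $\int(1+U)^{d/2-q}<\infty$.

(c) The kernel $\gamma^{(1)}_\nu-G_\nu$ converges locally uniformly on $\mathbb R^{2d}$. In particular, the renormalized density profile $\gamma_\nu^{(1)}(x,x)-\varrho_\nu$ converges locally uniformly.

For $U=|x|^2$, part (b) gives every $q>d$. These are exactly the exponents for which $(-\Delta+|x|^2)^{-1}\in\mathfrak S^q$.

**Theorem 2.** There is $K_0=K_0(d,\alpha,C_0,w)$ such that the following holds for $\mu\le-K_0$. Let $U_n$ be traps satisfying (U) with the same constants, with $U_n\to0$ locally uniformly. At every off-diagonal point, the three limits
$$\lim_{\nu\to0}\lim_{n\to\infty}\gamma_\nu^{(k)}[U_n],\qquad \lim_{n\to\infty}\lim_{\nu\to0}\gamma_\nu^{(k)}[U_n],\qquad\lim_{(\nu,n)\to(0,\infty)}\gamma_\nu^{(k)}[U_n]$$
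exist and coincide. They are the correlation functions of the measure $\mathsf P=\lim_L\mathsf P_L$ for $U=0$, which is translation invariant.

An example is $U_n=\operatorname{dist}(\cdot,[-n,n]^d)^\alpha$, a growing box with soft walls.

Throughout, $w$ is fixed; we do not treat shrinking range. Unlike [6], we need $w$ to decay.

### 1.4 Method

The starting point is an idea of de Bouard, Debussche and Fukuizumi [2], from their study of the stochastic Gross–Pitaevskii equation. The Green function of the planar harmonic oscillator lies in no $L^p(dx\,dy)$, but it does lie in mixed spaces $L^r_xL^p_y$. They show that this suffices to Wick order with a position-dependent counterterm. They then obtain the Gibbs measure as a limit, without a density with respect to the Gaussian measure.

We apply this principle to the quantum gas. The norm $L^\infty_xL^2_y$ replaces the Hilbert–Schmidt norm, and the norms $L^q_xL^{q'}_y$ give the Schatten convergence. Two further steps are needed.

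1. We add a compactly supported background charge $r$ inside the Wick-ordered interaction. This makes the reference potential large everywhere, so the mixed norm becomes small. All strong-coupling effects are carried by the deterministic charge $r$.
2. We group Brownian loops by the unit cube containing their root, and centre each group. The groups are independent and interact through a positive definite form. Their cluster expansion converges uniformly in $\nu$ and in the volume, for a background charge of any size.

We use the loop representations of Ginibre [10] and Symanzik [17] in Poisson form (see [12]), and a Gaussian linearization as in [6].

## 2. Paths and renormalization

### 2.1 Path measures

Let $p_T$ be the kernel of $e^{T\Delta}$, and let $\beta$ be the corresponding Brownian bridge from $0$ to $0$ on $[0,1]$. Let $\mathbb W^T_{x,x'}$ be $p_T(x-x')$ times the law of
$$\omega(t)=x+\tfrac tT(x'-x)+\sqrt T\,\beta(t/T),\qquad 0\le t\le T.\tag{2.1}$$
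We write $T$ for the duration of a path and $\int_\omega f=\int_0^Tf(\omega(t))\,dt$. We also set
$$D=\sup_t|\omega(t)-\omega(0)|\le|x-x'|+\sqrt T\|\beta\|_\infty .$$

Put $\tau_\nu=\nu\sum_{n\ge1}\delta_{n\nu}$, and let $\tau_0$ be Lebesgue measure on $(0,\infty)$. Then $\int f\,d\tau_\nu=\int_0^\infty f(T_\nu)\,dT$, where $T_\nu=\nu\lceil T/\nu\rceil$. In particular $\int f\,d\tau_\nu\le\int f\,d\tau_0$ for nonincreasing $f\ge0$.

For $\nu\in[0,1]$ and a continuous potential $V\ge\kappa\ge1$, define the open path measure and the loop measure by
$$m_{x,x'}(d\omega)=\int\tau_\nu(dT)\,\mathbb W^T_{x,x'}(d\omega)\,e^{-\int_\omega V},\qquad m(d\omega)=\int dx\,\frac1T\,m_{x,x}(d\omega).$$
A superscript $0$ will indicate $\nu=0$.

For $i\in\mathbb Z^d$ let $Q_i=i+[0,1)^d$, and let $m_i$ be the restriction of $m$ to $\{\omega(0)\in Q_i\}$. Let $\bar m_i\ge m_i$ be the same measure for $V\equiv\kappa$.

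The function $T^{1-d/2}e^{-\kappa T/2}$ is nonincreasing, and its integral is at most $C\kappa^{-1/2}$. Hence, for integers $l\ge2$ and $q\ge0$, uniformly in $\nu$,
$$\int T^l\,d\bar m_0\le C\,l!\,(2/\kappa)^{l-2}\kappa^{-1/2}\le l!\,(C\kappa^{-1/4})^l,\qquad \int T^l\langle D\rangle^q\,d\bar m_0\le C_{l,q}\kappa^{-1/2}.\tag{2.2}$$
For $\nu=0$ and $l=2$, the first integral is the squared $L^\infty_xL^2_y$ norm of the kernel of $(\kappa-\Delta)^{-1}$.

To pass to a limit $\nu_n\to0$ in a path integral, we use (2.1) with duration $T_{\nu_n}$. The integration variables $(T,x,\beta)$ then do not depend on $n$. For fixed values of these variables, the paths $\omega_n$, rescaled to $[0,1]$, converge uniformly. Thus $\int_{\omega_n}V_n\to\int_\omega V$ whenever $V_n\to V$ locally uniformly. For bounded $|x-x'|$, the quantity $T_\nu p_{T_\nu}(x-x')e^{-T_\nu}\langle D\rangle^q$ has the integrable majorant
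$$C\,T^{1-d/2}e^{-T}\big(1+\sqrt{T+1}\,\|\beta\|_\infty\big)^q.\tag{2.3}$$

### 2.2 The counterterm equation

For $\nu\in[0,1]$ define
$$\tilde\rho^V_\nu(x)=\int\tau_\nu(dT)\int\mathbb W^T_{x,x}(d\omega)\,\big(e^{-\int_\omega V}-e^{-T}\big).$$
For $\nu>0$ this equals $\rho_\nu^V(x)-\varrho_\nu$, where $\rho^V_\nu(x)$ is the total mass of $m_{x,x}$.

The next lemma uses a contraction argument, as in [5]. From now on $\kappa\ge2$ is the constant of Proposition 4 below, which depends only on $d,\alpha,w$.

**Lemma 3.** There is $K_0\ge\max(16,4\kappa)$, depending only on $d,\alpha,C_0,w$, with the following property. Let $U$ satisfy (U), let $K\ge K_0$, and put $u=K+U$. Let $b$ be continuous with $\frac38u\le b\le\frac32u$. Then for every $\nu\in[0,1]$ the equation
$$V=b-\tfrac\nu2w(0)+w*\tilde\rho_\nu^V\tag{2.4}$$
has a unique continuous solution with $u/4\le V\le2u$.

Moreover, fix $K$, and let such data $U_n,b_n$ converge locally uniformly. Suppose $\nu_n$ is constant or tends to $0$. Then the solutions converge locally uniformly to the solution for the limiting data.

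*Proof.* Let $\mathcal B$ be the set of continuous $V$ with $u/4\le V\le2u$, with the complete metric $\|(V-V')/u\|_\infty$. By (U), $u(\omega(t))\le C_0u(x)\langle D\rangle^\alpha$ along a path starting at $x$.

For $V\in\mathcal B$ we have $|e^{-\int_\omega V}-e^{-T}|\le e^{-T}\min(1,\int_\omega V)$. Therefore
$$|\tilde\rho^V_\nu(x)|\le C\int_0^\infty T^{-d/2}e^{-T/2}\min(1,Tu(x))\,dT\le C\sqrt{u(x)}\le CK^{-1/2}u(x).$$
For $V,V'\in\mathcal B$ we have $|e^{-\int_\omega V}-e^{-\int_\omega V'}|\le e^{-KT/4}\int_\omega|V-V'|$. Therefore
$$|\tilde\rho^V_\nu-\tilde\rho^{V'}_\nu|\le CK^{-1/2}\,\|(V-V')/u\|_\infty\,u .$$
Since $|w|*u\le Cu$, the right side of (2.4) defines a contraction of $\mathcal B$ for large $K$.

For the last claim, note that $|\tilde\rho_{\nu_n}^{V_n}(x)|\le C\langle x\rangle^\alpha$. The functions $w*\tilde\rho^{V_n}_{\nu_n}$ are therefore locally bounded and equicontinuous. Every subsequence of $(V_n)$ thus has a locally uniformly convergent subsequence. By dominated convergence with (2.3), its limit solves the limiting equation. Uniqueness finishes the proof. ∎

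Fix a continuous, compactly supported $\chi:\mathbb R^d\to[0,1]$ equal to $1$ on the unit ball. Put $\chi_L=\chi(\cdot/L)$ and $\chi_\infty=1$. We apply Lemma 3 with
$$b=U-\mu-w*r,$$
where $K$ and $r$ are chosen as follows.

*For Theorem 2,* take $K=-\mu$ and $r=0$. Then $b=u$.

*For Theorem 1,* take any $K\ge\max(K_0,8|\mu|+8)$ and $r=-(K/\bar w)\chi_R$. Choose $R$ so large that $U\ge K$ outside the ball $B_R$ and $|w*r+K\chi_R|\le1$. The second condition can be met because $\chi$ is uniformly continuous. Then $u/2\le U+K\chi_R\le u$, and so $\frac38u\le b\le\frac98u$.

Write $V_\nu$ for the solution of (2.4). It satisfies $V_\nu\ge K/4\ge\kappa$.

### 2.3 The classical measure

Since $w$ is continuous and positive definite, there is a continuous map $x\mapsto(g_j(x))_{j\ge1}$ into real $\ell^2$ such that
$$w(x-x')=\sum_jg_j(x)g_j(x').$$
We associate with a finite signed measure $y$ the vector $(y(g_j))_j\in\ell^2$. Then $\|y\|^2=\iint w(x-x')\,y(dx)\,y(dx')$. Integrable functions are regarded as measures.

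Let $V=V_0$, $h=-\Delta+V$ and $G=h^{-1}$. Let $\mathsf G$ be the centred, phase-invariant complex Gaussian measure with covariance $G$.

For bounded, compactly supported real $f$, the operator $G^{1/2}fG^{1/2}$ is Hilbert–Schmidt, because $G\in L^\infty_xL^2_y$. Hence the Wick square ${:}|\phi|^2{:}(f)$ is defined in $L^2(\mathsf G)$. It has the form $\sum_j\lambda_j(|\xi_j|^2-1)$, where the $\lambda_j$ are the eigenvalues of $G^{1/2}fG^{1/2}$ and the $\xi_j$ are independent standard complex Gaussians.

For $L<\infty$ put $\Phi_L=({:}|\phi|^2{:}(\chi_Lg_j))_j$. Then
$$\mathbb E_{\mathsf G}\|\Phi_L\|^2=\iint\chi_L(x)\chi_L(x')\,w(x-x')\,G(x,x')^2\,dx\,dx'<\infty .$$
Define
$$Z_{0,L}(y)=\mathbb E_{\mathsf G}\,e^{-\frac12\|y+\Phi_L\|^2},\qquad d\mathsf P_L=\frac{e^{-\frac12\|r+\Phi_L\|^2}}{Z_{0,L}(r)}\,d\mathsf G .$$
Formally setting $L=\infty$, expanding the square and using (2.4) gives (1.1).

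## 3. The loop representation

Let $U$ be a trap and $\nu>0$. Write $V=V_\nu$, $h=-\Delta+V$ and $\rho=\rho^V_\nu$. Since $\operatorname{tr}e^{-\nu h}\le p_\nu(0)\int e^{-\nu V}<\infty$, the measure $m$ is finite, $T$ has all moments under $m$, and $\rho\in L^1$.

Expanding the square and using (2.4), we find
$$\nu H_n=\nu\sum_{j=1}^nh_j+\frac12\Big\|\nu\sum_{j=1}^n\delta_{x_j}-\rho+r\Big\|^2-\frac12\|\rho-r\|^2 .\tag{3.1}$$
The last term does not depend on $n$, so it cancels in $\gamma^{(k)}_\nu$.

A *charge* is a measurable family $y=(y^s)_{s\in[0,1)}$ of signed measures with $|y|:=\sup_s|y^s|(\mathbb R^d)<\infty$. It defines a vector in $\mathcal H=L^2([0,1);\ell^2)$, with
$$(y,y')=\int_0^1ds\iint w(x-x')\,y^s(dx)\,y'^s(dx'),\qquad\|y\|^2\le w(0)|y|^2.$$
A single measure is regarded as a charge independent of $s$. Let $\mathcal Y_M$ be the set of charges supported in $B_M$ with $|y|\le M$.

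A path of duration $T\in\nu\mathbb N$ carries the charge
$$\ell^s_\omega=\nu\sum_{j=0}^{T/\nu-1}\delta_{\omega(\nu(j+s))},\qquad|\ell_\omega|=T.$$
For $\nu=0$ we set $\ell_\omega=\int_0^T\delta_{\omega(t)}\,dt$.

Let $\Pi$ be a Poisson process of loops with intensity $m$. By cyclicity of the trace, $\int\ell^s_\omega\,dm=\rho$ for every $s$. Define
$$X=\sum_{\omega\in\Pi}\ell_\omega-\rho,\qquad Z_{\nu,L}(y)=\mathbb E\,e^{-\frac12\|y+\chi_LX\|^2},\qquad S_{\nu,L}(y)=\frac{Z_{\nu,L}(y)}{Z_{\nu,L}(0)}.$$
We define $S_{0,L}$ from $Z_{0,L}$ in the same way.

Ginibre's representation ([10]; see also [7, Appendix A]), applied to (3.1), reads
$$\gamma_\nu^{(k)}(\mathbf x,\mathbf x')=\sum_{\pi\in S_k}\int\prod_{a=1}^km_{x_a,x'_{\pi(a)}}(d\omega_a)\;\frac{S_{\nu,\infty}\big(r+\sum_a\ell_{\omega_a}\big)}{S_{\nu,\infty}(r)}.\tag{3.2}$$
To see this form of it, apply the Feynman–Kac formula on $[0,\nu]$ and decompose the permutations in the bosonic projection. The chains ending at the external points give the open paths. A cycle of length $j$ gives a loop of duration $T=j\nu$ with weight $1/j=\nu/T$. The sum over unordered families of loops is $\exp(\int dm)$ times the expectation over $\Pi$, and this factor cancels in the ratio.

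## 4. Estimates uniform in $\nu$ and in the volume

**Proposition 4.** There is $\kappa\ge2$, depending only on $d,\alpha,w$, with the following properties. Let $\nu\in(0,1]$ and $L\in[1,\infty]$, and let $V\ge\kappa$ be continuous with $\int e^{-\nu V}<\infty$.

(a) For every charge $y$,
$$\tfrac12e^{-|y|-\|y\|^2}\le S_{\nu,L}(y)\le2e^{|y|}.$$

(b) For every $M$, $S_{\nu,L}(y)\to S_{\nu,\infty}(y)$ as $L\to\infty$, uniformly in $\nu$, $V$ and $y\in\mathcal Y_M$.

*Proof.* Put
$$X_i=\sum_{\omega\in\Pi,\ \omega(0)\in Q_i}\ell_\omega-\int\ell_\omega\,dm_i,\qquad Y_i=\chi_LX_i .$$
The $Y_i$ are independent and centred, and $|Y_i|$ has all moments. For finite $\Lambda\subset\mathbb Z^d$ let
$$Z_\Lambda(y)=\mathbb E\exp\Big(-\frac12\Big\|y+\sum_{i\in\Lambda}Y_i\Big\|^2\Big).$$
The function $v\mapsto e^{-\|v\|^2/2}$ is 1-Lipschitz, and $\mathbb E\|\sum_{i\notin\Lambda}Y_i\|^2\le w(0)\sum_{i\notin\Lambda}\int T^2dm_i$. Hence $Z_\Lambda(y)\to Z_{\nu,L}(y)$ as $\Lambda\uparrow\mathbb Z^d$, for fixed $\nu$ and $V$.

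**Step 1: one cube.** For $\sigma\in\mathcal H$, $k\ge1$ and $\mathbf s\in[0,1)^k$, consider the complex measure
$$\mathcal M=\mathbb E\big[e^{\mathrm i(\sigma,Y_i)}\,Y_i^{s_1}\otimes\dots\otimes Y_i^{s_k}\big]$$
on $(\mathbb R^d)^k$. We claim that
$$|\mathcal M|(Q_{i+z_1}\times\dots\times Q_{i+z_k})\le b_{\mathbf s}(\mathbf z),\tag{4.1}$$
where $b_{\mathbf s}$ does not depend on $i$ or $\sigma$ and satisfies
$$\sum_{\mathbf z}b_{\mathbf s}(\mathbf z)\le k!\,\varepsilon^k,\qquad \sum_{\mathbf z}b_{\mathbf s}(\mathbf z)\prod_a\langle z_a\rangle^\alpha\le C_k,\qquad\varepsilon=C\kappa^{-1/4}.\tag{4.2}$$
The constants do not depend on $\nu,V,L$ or $\mathbf s$.

Let $\vartheta(\omega)=(\sigma,\chi_L\ell_\omega)$. Differentiating the characteristic functional of the Poisson process gives
$$\mathcal M=e^F\sum_{\mathcal P}\bigotimes_{B\in\mathcal P}\mathcal M_B,\qquad F=\int(e^{\mathrm i\vartheta}-1-\mathrm i\vartheta)\,dm_i .$$
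Here $\mathcal P$ runs over the partitions of $\{1,\dots,k\}$, and
$$\mathcal M_{\{a\}}=\int(e^{\mathrm i\vartheta}-1)\,\chi_L\ell^{s_a}_\omega\,dm_i,\qquad \mathcal M_B=\int e^{\mathrm i\vartheta}\bigotimes_{a\in B}\chi_L\ell_\omega^{s_a}\,dm_i\quad(|B|\ge2).$$
Define
$$c_{\{a\}}=\Big(\int\ell^{s_a}_\omega(Q_{z_a})^2\,d\bar m_0\Big)^{1/2},\qquad c_B=\int\prod_{a\in B}\ell^{s_a}_\omega(Q_{z_a})\,d\bar m_0\quad(|B|\ge2).$$
For $|B|\ge2$, the variation of $\mathcal M_B$ on $\prod_{a\in B}Q_{i+z_a}$ is at most $c_B$.

The singletons are controlled by the factor $e^F$. Put $\lambda=\int(1-\cos\vartheta)\,dm_i$. Then $|e^F|=e^{-\lambda}$ and $\int|e^{\mathrm i\vartheta}-1|^2dm_i=2\lambda$. By Cauchy–Schwarz,
$$|\mathcal M_{\{a\}}|(Q_{i+z_a})\le\sqrt{2\lambda}\,c_{\{a\}}.$$
Since $e^{-\lambda}(2\lambda)^{j/2}\le\sqrt{j!}$ for all $\lambda\ge0$, the bound (4.1) holds with
$$b_{\mathbf s}(\mathbf z)=\sum_{\mathcal P}|\mathcal P|!\prod_{B\in\mathcal P}c_B .$$

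For a loop rooted in $Q_0$ we have $\sum_z\ell^s_\omega(Q_z)=T$, and $\ell^s_\omega(Q_z)\le C_qT\langle D\rangle^q\langle z\rangle^{-q}$ for every $q$. Take $q=d+1+\alpha$ and apply (2.2). For every block $B$, including singletons, the sum of $c_B$ over its arguments is at most $|B|!\,(C\kappa^{-1/4})^{|B|}$. With the weights $\langle z_a\rangle^\alpha$, the sum is at most $C_{|B|}$. Now (4.2) follows from the identity
$$\sum_{\mathcal P}|\mathcal P|!\prod_{B\in\mathcal P}|B|!=2^{k-1}k!.$$
Both sides of it count the ways to order $k$ objects and cut the resulting list into nonempty pieces.

**Step 2: the expansion.** We use the forest formula of Brydges–Kennedy and Abdesselam–Rivasseau [1, 3]. Let $f$ be a smooth function of variables $t_{ij}$ indexed by the unordered pairs in a finite set. Then
$$f(\mathbf 1)=\sum_{\text{forests }\mathsf F}\int_{[0,1]^{\mathsf F}}dt\,\Big(\prod_{e\in\mathsf F}\partial_e\Big)f(t^{\mathsf F}).$$
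Here $t^{\mathsf F}_{ij}$ is the minimum of $t_e$ along the path from $i$ to $j$ in $\mathsf F$, and is $0$ if there is no such path. With $t^{\mathsf F}_{ii}=1$, the matrix $t^{\mathsf F}$ is positive semidefinite.

Add a vertex $*$ with $Y_*=y$. For finite nonempty $I\subset\mathbb Z^d\cup\{*\}$ define
$$\zeta(I)=\sum_{\text{trees }\mathsf T\text{ on }I}\int_{[0,1]^{\mathsf T}}dt\;\mathbb E\Big[\prod_{\{i,j\}\in\mathsf T}\big(-(Y_i,Y_j)\big)\,e^{-\frac12\sum_{i,j\in I}t^{\mathsf T}_{ij}(Y_i,Y_j)}\Big].\tag{4.3}$$
Apply the forest formula to $\exp(-\frac12\sum t_{ij}(Y_i,Y_j))$. By independence, the expectation factorizes over the components of the forest. Isolating the component of $*$, or that of a given $i\in\Lambda$, gives
$$Z_\Lambda(y)=\sum_{A\subset\Lambda}\zeta(A\cup\{*\})\,Z_{\Lambda\setminus A}(0),\qquad Z_\Lambda(0)=\sum_{I:\,i\in I\subset\Lambda}\zeta(I)\,Z_{\Lambda\setminus I}(0).\tag{4.4}$$

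**Step 3: summing the trees.** Let $W=\sum_zJ(z)$ and $\eta=16W\varepsilon$, and assume $\varepsilon\le1$. We claim that for $n\ge1$, with $A\subset\mathbb Z^d$,
$$\sum_{|A|=n,\ i\notin A}|\zeta(A\cup\{i\})|\le\eta^n,\qquad\sum_{|A|=n}|\zeta(A\cup\{*\})|\le e^{|y|}\eta^n.\tag{4.5}$$

Label the root $0$ and the other vertices $1,\dots,n$. Let $i_0,\dots,i_n$ be their positions, with $i_0=0$ if the root is $*$. The vertex $*$ satisfies (4.1) with $b_{\mathbf s}(\mathbf z)=\prod_a|y^{s_a}|(Q_{z_a})$. The sum of this function is at most $|y|^k\le k!\,e^{|y|}$.

Fix $\mathsf T$ and $t$. In the exponential in (4.3), and only there, project all vectors onto a finite-dimensional subspace of $\mathcal H$. Since $t^{\mathsf T}$ is positive semidefinite, the exponential becomes an average of $\prod_ve^{\mathrm i(\sigma_v,Y_{i_v})}$ over Gaussian vectors $(\sigma_v)$ with covariance $t^{\mathsf T}\otimes\mathrm{Id}$.

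Fix $(\sigma_v)$, and write the inner product on each edge $e$ as an integral over $s_e$ and two space variables. By independence, the expectation produces one measure $\mathcal M$ at each vertex. By (4.1), its absolute value is at most
$$\int\prod_eds_e\sum_{(z_{e,v})}\ \prod_{e=\{v,v'\}}J(i_v+z_{e,v}-i_{v'}-z_{e,v'})\prod_vb_{(s_e)_{e\ni v}}\big((z_{e,v})_{e\ni v}\big).\tag{4.6}$$
This bound does not depend on $(\sigma_v)$, on $t$, or on the subspace. By dominated convergence it also bounds the expectation in (4.3).

Sum (4.6) over all $i_1,\dots,i_n\in\mathbb Z^d$, starting from the leaves. This gives a factor $W^n$. Let $k_v$ be the degree of $v$. By (4.2), the remaining sums give at most $\varepsilon^n\prod_vk_v!$, with an extra factor $e^{|y|}$ if the root is $*$.

There are $(n-1)!/\prod_v(k_v-1)!$ trees with given degrees, and $\sum_vk_v=2n$. Hence
$$\sum_{\mathsf T}\prod_vk_v!=(n-1)!\sum_{(k_v)}\prod_vk_v\le(n-1)!\,16^n .$$
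Each set $A$ has $n!$ labellings, so (4.5) follows.

We also need a tail bound. For every vertex $v''$,
$$\langle i_{v''}-i_0\rangle\le\prod_{e=\{v,v'\}}\langle z_{e,v}\rangle\,\langle i_v+z_{e,v}-i_{v'}-z_{e,v'}\rangle\,\langle z_{e,v'}\rangle .$$
Repeat the summation using (W) and the weighted bound in (4.2). For $y\in\mathcal Y_M$, the sums in (4.5) with the extra weight $\max_{j\in A}\langle j-i_0\rangle^\alpha$ are then at most $C_{n,M}$. Thus, if $3\eta<1$, for either type of root $o$,
$$\sum_{A\not\subset i_0+B_R,\ o\notin A}3^{|A|}\,|\zeta(A\cup\{o\})|\le\sum_{n\ge1}3^n\min\big(e^M\eta^n,\,C_{n,M}R^{-\alpha}\big)\xrightarrow[R\to\infty]{}0 .\tag{4.7}$$
The convergence is uniform in $\nu,V,L$ and $y\in\mathcal Y_M$.

**Step 4: ratios of partition functions.** Fix $\kappa\ge2$ so large that $\varepsilon\le1$, $3\eta\le\frac17$, and
$$\zeta(\{i\})=\mathbb Ee^{-\|Y_i\|^2/2}\ge1-\tfrac12w(0)\int T^2d\bar m_0\ge\tfrac34 .$$
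We use Kirkwood–Salsburg equations, as in [11]. Put $\Theta_\Lambda(A)=Z_{\Lambda\setminus A}(0)/Z_\Lambda(0)$ for $A\subset\Lambda$, and $\Theta_\Lambda(A)=0$ otherwise. For $i\in A\subset\Lambda$, apply the second identity of (4.4) to $(\Lambda\setminus A)\cup\{i\}$. This gives
$$\zeta(\{i\})\,\Theta_\Lambda(A)=\Theta_\Lambda(A\setminus\{i\})-\sum_{B\ne\emptyset,\ B\cap A=\emptyset}\zeta(B\cup\{i\})\,\Theta_\Lambda(A\cup B).\tag{4.8}$$

Let $N=\max_A3^{-|A|}\Theta_\Lambda(A)$, which is finite. By (4.5) and (4.8), every nonempty $A$ satisfies
$$3^{-|A|}\Theta_\Lambda(A)\le\tfrac43\big(\tfrac13+\tfrac16\big)N=\tfrac23N .$$
The maximum is therefore attained at $A=\emptyset$, so $\Theta_\Lambda(A)\le3^{|A|}$. The first identity of (4.4) now gives
$$\frac{Z_\Lambda(y)}{Z_\Lambda(0)}=\sum_A\zeta(A\cup\{*\})\,\Theta_\Lambda(A)\le e^{|y|}\sum_{n\ge0}7^{-n}\le2e^{|y|}.\tag{4.9}$$
Letting $\Lambda\uparrow\mathbb Z^d$ proves the upper bound in (a). The parallelogram law and Cauchy–Schwarz give $S_{\nu,L}(y)S_{\nu,L}(-y)\ge e^{-\|y\|^2}$. The lower bound follows.

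**Step 5: uniform convergence.** Define
$$\mathfrak d(A)=\lim_{R\to\infty}\ \sup\,|\Theta_\Lambda(A)-\Theta_{\Lambda'}(A)|,$$
where the supremum is over $\nu,V,L$ and finite $\Lambda,\Lambda'\supset B_R\cap\mathbb Z^d$. Then $\mathfrak d_*:=\sup_A3^{-|A|}\mathfrak d(A)\le2$, and $\mathfrak d(\emptyset)=0$.

Subtract the equations (4.8) for $\Lambda$ and $\Lambda'$. By (4.7), the sum over $B$ can be restricted to a fixed finite family of sets, with a uniformly small error. Passing to the limit gives $\mathfrak d_*\le\frac23\mathfrak d_*$, so $\mathfrak d_*=0$. By (4.7) and the identity in (4.9),
$$Z_\Lambda(y)/Z_\Lambda(0)\to S_{\nu,L}(y)\quad\text{as }\Lambda\uparrow\mathbb Z^d,$$
uniformly in $\nu$, $V$, $L\in[1,\infty]$ and $y\in\mathcal Y_M$.

It therefore suffices to prove (b) for $Z_\Lambda(y)/Z_\Lambda(0)$ with $\Lambda$ fixed. We have $Z_\Lambda(0)=\Theta_\Lambda(\Lambda)^{-1}\ge3^{-|\Lambda|}$, and
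$$\mathbb E\Big\|(1-\chi_L)\sum_{i\in\Lambda}X_i\Big\|^2\le w(0)\sum_{i\in\Lambda}\int T^2\,\mathbf 1(\omega\not\subset B_L)\,d\bar m_i .$$
By (2.2), the right side tends to $0$ as $L\to\infty$, uniformly in $\nu$. The Lipschitz property of $e^{-\|v\|^2/2}$ gives (b). ∎

## 5. The limit with a localized interaction

**Proposition 5.** Let $\nu_n\to0$, and let $V_n$ be as in Proposition 4, with $V_n\to V$ locally uniformly. Let $L<\infty$, and define $Z_{0,L}$ and $\mathsf P_L$ using $V$.

(i) If charges $y_n$ converge in $\mathcal H$ to a finite signed measure $y$, then $Z_{\nu_n,L}(y_n)\to Z_{0,L}(y)$.

(ii) The correlation functions of $\mathsf P_L$ are
$$\gamma^{(k)}_{0,L}(\mathbf x,\mathbf x')=\sum_{\pi\in S_k}\int\prod_am^0_{x_a,x'_{\pi(a)}}(d\omega_a)\;\frac{S_{0,L}\big(r+\chi_L\sum_a\ell_{\omega_a}\big)}{S_{0,L}(r)}.\tag{5.1}$$

*Proof.* Let $f$ be real, continuous and compactly supported. We first establish two Gaussian identities, valid for $|\operatorname{Re}z|\,\|f\|_\infty<\kappa$:
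$$\mathbb E_{\mathsf G}\,e^{z\,{:}|\phi|^2{:}(f)}=\exp\int\Big(e^{z\int_\omega f}-1-z\int_\omega f\Big)dm^0,\tag{5.2}$$
$$\mathbb E_{\mathsf G}\Big[e^{z\,{:}|\phi|^2{:}(f)}\prod_a\phi(x_a)\overline{\phi(x'_a)}\Big]=\mathbb E_{\mathsf G}\big[e^{z\,{:}|\phi|^2{:}(f)}\big]\sum_\pi\prod_a\int e^{z\int_\omega f}dm^0_{x_a,x'_{\pi(a)}}.\tag{5.3}$$
The second is understood against test functions. All terms are analytic in the strip, so it suffices to consider small real $z$.

The logarithm of the left side of (5.2) is $\sum_{l\ge2}z^l\operatorname{tr}(Gf)^l/l$. On the right side, order the $l$ times along the loop and let $t_1,\dots,t_l$ be the cyclic gaps between them. The position of the root within the last gap contributes a factor $t_l$. By cyclic symmetry,
$$\int\Big(\int_\omega f\Big)^ldm^0=l!\int_{(0,\infty)^l}\frac{t_l}{t_1+\dots+t_l}\operatorname{tr}\prod_{j=1}^l(e^{-t_jh}f)\,dt=(l-1)!\operatorname{tr}(Gf)^l .$$
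This proves (5.2). The measure $\mathsf G$ tilted by $e^{z\,{:}|\phi|^2{:}(f)}$ is Gaussian with covariance $(h-zf)^{-1}$. Wick's theorem and the Feynman–Kac formula give (5.3).

Let $P_N$ be the orthogonal projection of $\mathcal H$ onto the vectors that do not depend on $s$ and whose coordinates vanish for $j>N$. Let $\xi$ be a standard Gaussian vector in $\mathbb R^N$, and put $g_\xi=\sum_{j\le N}\xi_jg_j$. For every charge $v$,
$$e^{-\frac12\|P_Nv\|^2}=\mathbb E_\xi\exp\Big(\mathrm i\int_0^1v^s(g_\xi)\,ds\Big).\tag{5.4}$$
The same linearization applies to $P_N(y+\Phi_L)$. Combine it with (5.3) for $z=\mathrm i$ and $f=\chi_Lg_\xi$, and let $N\to\infty$ by dominated convergence. This proves (ii).

For (i), we may take $y_n=y$, because $Z_{\nu,L}$ is 1-Lipschitz on $\mathcal H$. The map $\psi(x)=\chi_L(x)(g_j(x))_j\in\ell^2$ is continuous and compactly supported. Hence
$$\epsilon_N:=\sup_x\|(\psi_j(x))_{j>N}\|\to0.$$
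For each $s$, the vector $\chi_L\ell^s_\omega$ is a Riemann sum for $\int_\omega\psi$. Therefore
$$\|(1-P_N)\chi_L\ell_\omega\|\le T\Big(\epsilon_N+\sup_{|t-t'|\le\nu}\|\psi(\omega(t))-\psi(\omega(t'))\|\Big).$$

The left side vanishes unless $\omega$ meets $\operatorname{supp}\chi_L$. The indicator of that event is at most $C_L\langle D\rangle^{d+1}\langle\omega(0)\rangle^{-d-1}$. So (2.3), multiplied by $\langle x\rangle^{-d-1}$, is an integrable majorant. Dominated convergence gives
$$\limsup_n\mathbb E\|(1-P_N)\chi_LX\|^2=\limsup_n\int\|(1-P_N)\chi_L\ell_\omega\|^2dm\le C_L\epsilon_N^2 .$$
Also $(1-P_N)y\to0$ and $\mathbb E_{\mathsf G}\|(1-P_N)\Phi_L\|^2\to0$. It thus suffices to prove (i) with $P_N$ inserted, for fixed $N$.

We have $\int_0^1\ell^s_\omega(f)\,ds=\int_\omega f$. By (5.4), with $f=\chi_Lg_\xi$,
$$\mathbb E\,e^{-\frac12\|P_N(y+\chi_LX)\|^2}=\mathbb E_\xi\Big[e^{\mathrm iy(g_\xi)}\exp\int\Big(e^{\mathrm i\int_\omega f}-1-\mathrm i\int_\omega f\Big)dm\Big].$$
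The expression in brackets has modulus at most $1$. The loop integrand is at most $T^2\|f\|_\infty^2$, and it vanishes unless $\omega$ meets $\operatorname{supp}\chi_L$. With the same majorant, the loop integral converges to the one against $m^0$. By (5.2), the limit of the whole expression is $\mathbb E_{\mathsf G}e^{-\frac12\|P_N(y+\Phi_L)\|^2}$. ∎

## 6. Proofs of the theorems

### 6.1 Pointwise convergence and construction of the measure

Let $\nu_n\to0$. In the setting of Theorem 1, let $V_n=V_{\nu_n}$. In the setting of Theorem 2, let $V_n$ solve (2.4) for $(\nu_n,U_n)$. In both cases Lemma 3 gives $V_n\to V_0$ locally uniformly.

By Proposition 5(i), the bounds of Proposition 4(a) also hold for $S_{0,L}$. Proposition 4(b) lets us exchange the limits in $n$ and $L$. Thus, for every compactly supported finite signed measure $y$,
$$S_0(y):=\lim_{L\to\infty}S_{0,L}(y)=\lim_{n\to\infty}S_{\nu_n,\infty}(y_n)\tag{6.1}$$
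whenever $y_n\to y$ in $\mathcal H$ and the $y_n$ lie in a fixed $\mathcal Y_M$. For fixed $(T_a,\beta_a)$ as in Section 2.1, this applies to $y_n=r+\sum_a\ell_{\omega_{a,n}}$, by convergence of Riemann sums.

By Proposition 4(a), the ratios in (3.2) and (5.1) are at most $C_re^{\sum_aT_a}$, where $C_r=4e^{2|r|+\|r\|^2}$. Also $V_n\ge2$ and $p_T(x-x')\le C|x-x'|^{-d}$. Dominated convergence shows that at off-diagonal points
$$\lim_n\gamma^{(k)}_{\nu_n}=\lim_L\gamma^{(k)}_{0,L}=\gamma^{(k)}:=\sum_\pi\int\prod_am^0_{x_a,x'_{\pi(a)}}(d\omega_a)\,\frac{S_0\big(r+\sum_a\ell_{\omega_a}\big)}{S_0(r)}>0 .\tag{6.2}$$
The same bound on the ratios gives
$$0\le\gamma_\nu^{(k)}(\mathbf x,\mathbf x')\le C_r\sum_\pi\prod_a\int\tau_\nu(dT)\,e^{-T(-\Delta+V_\nu-1)}(x_a,x'_{\pi(a)}).\tag{6.3}$$
With $\nu=0$ on the right, (6.3) also holds for $\gamma_{0,L}^{(k)}$ and $\gamma^{(k)}$. In particular, for every test function $\varphi$,
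$$\mathbb E_{\mathsf P_L}|\phi(\varphi)|^{2k}\le C_r\,k!\,(K/4-1)^{-k}\|\varphi\|_2^{2k}.\tag{6.4}$$

The measures $\mathsf P_L$ are phase invariant. So all their moments converge, by (6.2) and (6.3). By (6.4), the characteristic functionals
$$\mathbb E_{\mathsf P_L}e^{\mathrm i\operatorname{Re}\phi(\varphi)}=\sum_{k\ge0}\frac{(-1)^k}{4^k(k!)^2}\,\mathbb E_{\mathsf P_L}|\phi(\varphi)|^{2k}$$
converge to a functional that is continuous for the $L^2$ norm. Minlos' theorem gives a measure $\mathsf P$, and the finite-dimensional distributions converge to those of $\mathsf P$. By (6.4), $\mathsf P$ has correlation functions $\gamma^{(k)}$ and is determined by its moments.

### 6.2 Theorem 1(a)

The matrices $\gamma_\nu^{(k)}$ do not involve $K$, $r$ or $\chi$. By (6.2), neither does $\mathsf P$.

Consequently $\mathsf P$ satisfies (6.4) for every large $K$, with a constant $C_r$ that depends on $K$ but not on $k$. Hence
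$$\mathbb E_{\mathsf P}\,e^{t|\phi(\varphi)|^2}<\infty\qquad\text{for all }t>0.$$
For $0\le\varphi\not\equiv0$, the variable $\phi(\varphi)$ is centred. It is not identically zero, because $\gamma^{(1)}>0$. No such Gaussian variable has all these exponential moments, so $\mathsf P$ is not Gaussian.

### 6.3 Theorem 1(b)

Pointwise convergence is (6.2). For the norms, we bound the kernels in (6.3) in mixed spaces.

Since $K\ge16$, we have $V_\nu-1\ge1+u/8$. Along a path starting at $x$, we have $u(\omega(t))\ge u(x)/(C_0\langle D\rangle^\alpha)$. Hence
$$e^{-\int_\omega(V_\nu-1)}\le Ce^{-T}\langle D\rangle^{2\alpha}(1+Tu(x))^{-2}.$$
Integrating against $\mathbb W^T_{x,x'}$ gives
$$e^{-T(-\Delta+V_\nu-1)}(x,x')\le C\,p_{2T}(x-x')\,(1+Tu(x))^{-2}.$$
The right side at $T$ is at most a constant times its value at any $T'\in[T,2T]$. So each factor in (6.3) is bounded, uniformly in $\nu\in[0,1]$, by
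$$\mathcal G(x,x')=C\int_0^\infty p_{2T}(x-x')\,(1+Tu(x))^{-2}\,dT .$$
Let $2\le q\le\infty$ and $1/q+1/q'=1$. Since $\|p_{2T}\|_{q'}=CT^{-d/(2q)}$, Minkowski's inequality gives
$$\|\mathcal G(x,\cdot)\|_{L^{q'}}\le C\,u(x)^{-1+d/(2q)}.\tag{6.5}$$

The Hermitian kernel $A_\nu=\gamma^{(k)}_\nu-\gamma^{(k)}$ tends to $0$ almost everywhere. It is dominated by $C\sum_\pi\prod_a\mathcal G(x_a,x'_{\pi(a)})$.

*Operator norm.* By (6.5) with $q=2$, the operator $\mathbf 1_{|\mathbf x|\le M}A_\nu$ tends to $0$ in Hilbert–Schmidt norm for each $M$. Now take $q=\infty$ in (6.5). The absolute row integrals of $\mathbf 1_{|\mathbf x|>M}A_\nu$ tend to $0$ as $M\to\infty$, uniformly in $\nu$ and $\mathbf x$. Its absolute column integrals are bounded, because $A_\nu$ is Hermitian. The Schur test gives $\|A_\nu\|\to0$.

*Schatten norms.* Russo's inequality [16] states that a Hermitian kernel $A$ satisfies
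$$\|A\|_{\mathfrak S^q}\le\|A\|_{L^q_{\mathbf x}L^{q'}_{\mathbf x'}},\qquad2\le q<\infty.$$
It extends from square integrable kernels to ours by truncation and lower semicontinuity. If $\int u^{d/2-q}<\infty$, then (6.5) puts the dominating kernel in this mixed space. Dominated convergence gives $\|A_\nu\|_{\mathfrak S^q}\to0$.

### 6.4 Theorem 1(c)

Write $S=S_{\nu,\infty}$ and $\ell=\ell_\omega$. We claim that, uniformly in $\nu$,
$$|S(r+\ell)-S(r)|\le CTe^{T}.\tag{6.6}$$
For $T\ge1$ this follows from Proposition 4(a).

For $T\le1$, consider $t\mapsto e^{t^2\|\ell\|^2/2}S(r+t\ell)$. It is a Laplace transform, hence nonnegative and convex. By Proposition 4(a), it is bounded by a constant on $|t|\le2/T$. Its values at $0$ and $1$ therefore differ by at most $CT$. Since $\|\ell\|^2\le w(0)T^2$, (6.6) follows.

By (3.2),
$$(\gamma^{(1)}_\nu-G_\nu)(x,x')=\int\tau_\nu(dT)\int\mathbb W^T_{x,x'}(d\omega)\Big[e^{-\int_\omega V_\nu}\frac{S(r+\ell_\omega)}{S(r)}-e^{-T}\Big].$$
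For $x,x'$ in a bounded set, (6.6) bounds the bracket in absolute value by $CTe^{-T}\langle D\rangle^\alpha$.

Let $\nu_n\to0$ and $(x_n,x'_n)\to(x,x')$. By (6.1) and the majorant (2.3), the integral converges to a limit that depends only on $(x,x')$. Convergence along all such sequences implies locally uniform convergence. This completes the proof of Theorem 1. ∎

### 6.5 Theorem 2

Section 6.1 applies to every sequence $\nu_n\to0$ and every subsequence of the traps. The limit (6.2) depends only on the solution of (2.4) for $U=0$ and $\nu=0$. So the joint limit exists, and it is the same for every admissible sequence of traps.

Translating all the $U_n$ by a fixed vector gives another admissible sequence. Hence the $\gamma^{(k)}$, and therefore $\mathsf P$, are translation invariant.

It remains to show that the inner limits in the two iterated limits exist. For fixed $n$, this is Theorem 1.

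For fixed $\nu>0$, Lemma 3 shows that the potentials $V_n$ converge locally uniformly. For $L<\infty$, the quantity $Z_{\nu,L}(y)$ depends only on the restriction of $m$ to loops meeting $\operatorname{supp}\chi_L$. These restrictions are dominated by the one for $V\equiv\kappa$, under which $1+T$ is integrable. They therefore converge in total variation, also with the weight $1+T$. Thus $Z_{\nu,L}(y)$ converges to a positive limit for every charge $y$.

By Proposition 4(b), $S_{\nu,\infty}(y)$ converges as $n\to\infty$ for every compactly supported charge $y$. By Proposition 4(a) and dominated convergence in (3.2), $\gamma^{(k)}_\nu[U_n]$ converges.

The joint limit and both inner limits exist, so both iterated limits equal the joint limit. ∎
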